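\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\tilde{\mathbf{A}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
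\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tay}{Tay}

\begin{document}

\title{Multivariate Robba rings for arbitrary $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To an almost totally ramified $p$-adic Lie extension of dimension $d$ of a $p$-adic field, we attach an integral Robba ring in $d$ variables with an absolute Frobenius lift and a Galois action. We show that \'etale modules over this ring classify all integral $p$-adic Galois representations. This extends a theorem of Kedlaya on crystalline representations and Lubin--Tate towers, and is stronger than his conjecture on descent to locally analytic vectors. We also show that his conjecture identifying locally analytic vectors with affinoid elements holds if and only if $d=1$.
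\end{abstract}

\maketitle

Fontaine's classification of $p$-adic Galois representations by $(\varphi,\Gamma)$-modules \cite{fontaine} rests on a ring of Laurent series in one variable, which lifts the field of norms of the cyclotomic tower together with its Frobenius and its Galois action. By a theorem of Cherbonnier--Colmez \cite{cc}, these series may be taken to converge on an annulus, and this is what connects the classification with $p$-adic analysis. Fontaine asked whether other $p$-adic Lie towers can play the same role. With one variable there are two obstacles. The action on the field of norms need not lift \cite{berger-lift, yuan}, and when it does lift, as for Lubin--Tate towers, overconvergence can fail \cite{fx}.

Kedlaya \cite{kedlaya} proposed to use several variables, in the form of overconvergent lifts of affinoid algebras of characteristic $p$, and he made two conjectures. The first \cite[Conjecture~12.10]{kedlaya} says that every locally analytic vector in the ring of overconvergent Witt vectors of the tower is an \emph{affinoid element}, that is, comes from a smooth affinoid algebra with a Galois action. The second \cite[Conjecture~12.13]{kedlaya} says that every representation descends to the locally analytic vectors. His main theorem \cite[Theorem~13.5]{kedlaya} treats crystalline representations and the Lubin--Tate tower of an unramified field. It does so by descending them to an affinoid neighborhood of a point in a multivariate construction of Berger \cite{berger-multi}. The closest later results are the following.
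\begin{itemize}
\item
For towers containing an unramified twist of the cyclotomic tower, Berger \cite{berger-la} proved descent to the pro-analytic vectors of the extended Robba ring. Porat \cite{porat} proved an integral descent theorem under Tate--Sen axioms, which applies to Lubin--Tate towers. In both cases the coefficient ring consists of all analytic vectors and has no given finite set of variables.
\item
For torsion towers of one-dimensional formal groups, Kiyohara \cite{kiyohara} classified representations by modules over a complete regular local ring built from periods of the formal group. That ring is not overconvergent, and its Frobenius need not lift an absolute Frobenius.
\item
For $\ZZ_p$-towers, Poyeton \cite{poyeton} related locally analytic vectors to overconvergent lifts of the field of norms, and asserted that the anticyclotomic tower has no such lift. Wei \cite{wei} has since constructed one for odd $p$. Our results agree with Wei's.
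\end{itemize}

The purpose of this paper is to construct the variables for every tower, with no formal group and no cyclotomic subtower, and to prove overconvergence for every representation. Let $K/\QQ_p$ be finite. Let $L/K$ be a Galois extension whose group $G$ is a $p$-adic Lie group of dimension $d \geq 1$ with open inertia subgroup. Let $k$ be the residue field of $L$ and put $q=p^d$. Let $\calS$ be the ring of series
\[
\sum_{j \in \ZZ,\ \nu \in \ZZ_{\geq 0}^{d-1}} c_{j,\nu}\, \pi^j Z^\nu \qquad (c_{j,\nu} \in W(k))
\]
such that, for some $r,C>0$,
\begin{equation} \label{eq:S}
v_p(c_{j,\nu}) + rj + C(1+|\nu|) \geq 0 \qquad \text{for all } j,\nu.
\end{equation}
In the notation of \cite[\S 2]{kedlaya}, $\calS$ is the increasing union of the regular noetherian rings
\[
S_N = \bA\langle Z_1/\pi^N, \dots, Z_{d-1}/\pi^N \rangle^\dagger = \bigcup_{r>0} S_N^r.
\]
Here $S_N^r$ is the completion of $W(k)[\pi^{\pm 1},Z]$ for the valuation $\min\{v_p(c_{j,\nu})+r(j+N|\nu|)\}$. Thus the $S_N$ are the integral Robba rings of a basis of affinoid neighborhoods of the origin in affine $(d-1)$-space over $k((\pi))$.

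Given commuting actions of $\varphi$ and $G$ on $\calS$, an \emph{\'etale $(\varphi,G)$-module} over $\calS$ is a finite free module with commuting semilinear actions of $\varphi$ and $G$, subject to two conditions. The matrix of $\varphi$ must be invertible, and the matrix of $g$ must be a continuous function of $g \in G$ with entries in some $S_N^r$. Write $\tA^\dagger_L$ for the ring of overconvergent Witt vectors of the tilt of $\widehat{L}$.

\begin{mainthm} \label{T:A}
There is an injective homomorphism $\calS \to \tA^\dagger_L$ with the following properties.
\begin{enumerate}
\item[(a)]
Modulo $p$, it sends each $Z_i$ to $0$, and sends $\pi$ to a uniformizer of a Frobenius twist of the field of norms of $L/K$.
\item[(b)]
Its image is stable under $\varphi$ and $G$. For $N \gg 0$ the ring $S_N$ is stable under $\varphi^d$ and $G$, the action of $G$ on $S_N^r$ is continuous for small $r$, and $\varphi^d$ lifts the absolute $q$-power Frobenius of $S_N/p$.
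\item[(c)]
Base extension to $\tA_L^\dagger$ induces an equivalence between \'etale $(\varphi,G)$-modules over $\calS$ and continuous representations of $\Gal(\overline{K}/K)$ on finite free $\ZZ_p$-modules.
\end{enumerate}
\end{mainthm}

In particular, every representation descends to one of the rings $S_N$, with $N$ depending on the representation. This implies \cite[Conjecture~12.13]{kedlaya} for all Galois towers (Corollary~\ref{C:conj}). One could hope to argue in the other direction by means of Kedlaya's first conjecture, but that conjecture is false as soon as there is more than one variable.

\begin{mainthm} \label{T:B}
Every locally analytic vector of $\tA^\dagger_L$ is an affinoid element if and only if $d=1$.
\end{mainthm}

Throughout, local analyticity is tested on each closed annulus separately (Definition~\ref{D:la}). With a single radius of analyticity for all annuli, the second conjecture already fails for a subtower of the cyclotomic tower \cite[\S 7.5]{wei}. We do not consider non-Galois towers.

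Here is the plan of the proof for $d \geq 2$. The differentials of locally analytic vectors lie in a vector bundle on the Fargues--Fontaine curve, which is $\calO(-1/d)$ by a theorem of Sen. We approximately integrate a Frobenius eigenvector of this bundle (\S\ref{sec:parameters}). We then measure how the primitive changes when a uniformizer of the field of norms is moved generically, and find that it changes exactly like the logarithm of a formal group of height $d$ (\S\ref{sec:variation}). This substitutes for the missing formal group. It produces coordinates on all annuli near the boundary, and these can be glued (\S\ref{sec:charts}, \S\ref{sec:bounded}). A change of variables then turns $\varphi^d$ into an absolute Frobenius lift, which forces the Galois action to be integral (\S\ref{sec:frobenius}). The case $d=1$ is simpler and is treated in \S\ref{sec:one}.

\begin{notation}
We keep $K,L,G,d,k,q$ as above and put $\frakg = \operatorname{Lie} G$. The subscript $C$ refers to the completion of $\overline{K}$, and $\calG_M$ is the absolute Galois group of $M$. We fix a uniform open normal subgroup $G_0$ of $G$ inside wild inertia and put $G_m = G_0^{p^m}$. For other Lie extensions, $G_m$ denotes the analogous filtration of some uniform open subgroup. We write $O(p^A)$ for a term of valuation at least $A$, and $c$ for a constant that may change from line to line. For commuting derivations we put $\partial^{[\mu]} = \partial^\mu/\mu!$.
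\end{notation}

\section{Period rings and displacements}
\label{sec:displacements}

\begin{defn}
Let $F'$ be a perfectoid field of characteristic $p$ with valuation $v$. For $s>0$ put $v_s(\sum p^i [x_i]) = \inf_i \{i + s v(x_i)\}$. Let $\tA^r_{F'} \subset W(F')$ be defined by the condition $i + r v(x_i) \to \infty$, and let $\tA^\dagger_{F'}$ be the union of these rings. For a compact interval $I \subset (0,r]$, let $B^I_{F'}$ be the completion of $\tA^r_{F'}[1/p]$ for $\min_{s \in I} v_s$. If $F'$ is the tilt of the completion of $M$, we use the subscript $M$ instead. We write $F$ for the tilt of $\widehat{L}$.
\end{defn}

\begin{remark} \label{R:standard}
We use the following standard facts \cite{ff, kedlaya-new, kl}.
\begin{enumerate}
\item[(a)]
The valuation $v_s(x)$ is multiplicative in $x$ and concave in $s$, and $v_s(\varphi x) = v_{ps}(x)$. The restriction maps between the rings $B^I$ are injective, and elements agreeing on overlaps can be glued. If $x \in \varprojlim_{I \subset (0,r]} B^I$ and $v_s(x)$ is bounded below, then $x \in \tA^r[1/p]$, and $v_s(x)$ tends to the $p$-adic valuation of $x$ as $s \to 0$.
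\item[(b)]
We have $B^I_L = (B^I_C)^{\calG_L}$, and the rings $B^I_{L'}$ for $L'/L$ finite have dense union in $B^I_C$.
\item[(c)]
The functor $T \mapsto \tilde{D}(T) = (T \otimes \tA^\dagger_C)^{\calG_L}$ is an equivalence from continuous representations of $\calG_K$ on finite free $\ZZ_p$-modules to \'etale $\varphi$-modules over $\tA_L^\dagger$ with a commuting action of $G$ that is continuous for the weak topology. Moreover $\tilde{D}(T) \otimes \tA^\dagger_C = T \otimes \tA^\dagger_C$.
\end{enumerate}
\end{remark}

\begin{defn} \label{D:la}
For locally analytic vectors of Banach representations, see \cite[\S 2]{bc}. The $G_m$-analytic vectors form a Banach space on which $\frakg$ acts by bounded operators, and the $G_m$-analytic norm of a given vector equals its original norm for $m \gg 0$. The coordinates of a locally analytic vector in a locally analytic basis are locally analytic. We write $dy$ for the linear form $X \mapsto X(y)$ on $\frakg$.

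An element of $\tA^r_L$ is \emph{locally analytic} if it is so in $B_L^{[r,r]}$. It is then locally analytic in $B_L^I$ for every $I \subset (0,r]$. Indeed, by Amice's theorem local analyticity means exponential decay of the Mahler coefficients of the orbit map, and $v_s \geq (s/r) v_r$ on $\tA^r_L$. An element of $\tA^\dagger_L$ is locally analytic if it is so in some $\tA^r_L$. The same definitions apply to $\tilde{D}(T)$.
\end{defn}

\begin{defn}
A \emph{uniformizer} of $F$ is an element $u$ such that $E = k((u))$ is the image of the field of norms \cite{wintenberger} under an integer power of Frobenius. We normalize $v$ so that $v(u)=1$ for the uniformizer in use; rescaling $v$ only reparametrizes $s$. For $g \in G_0$ put
\[
\xi_g = g(u)/u - 1, \qquad i(g) = v(\xi_g), \qquad G[\tau] = \{g \in G_0 : i(g) \geq \tau\}.
\]
Sen's comparison of the Lie and ramification filtrations \cite{sen-ram}, together with \cite[\S 3.3]{wintenberger}, gives
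\begin{equation} \label{eq:sen}
i(g) \asymp q^m \quad (g \in G_m \setminus G_{m+1}), \qquad [G : G[\tau]] \asymp \tau \quad (\tau \geq 1).
\end{equation}

Put $\varpi = [u]$. Each $y \in B^I_L$ is uniquely a convergent sum $\sum_{a \in \ZZ[1/p]} c_a \varpi^a$ with $c_a \in W(k)[1/p]$, and $v_s(y) = \min_a \{v_p(c_a) + as\}$. For $n \in \ZZ$ put
\[
R_n(y) = \sum_{a \in p^{-n}\ZZ} c_a \varpi^a, \qquad D_n(y) = \sum_{a \in p^{-n}\ZZ} p^n a\, c_a \varpi^a.
\]
\end{defn}

\begin{defn}
For $\tau>0$, let $F_\tau$ be the completed perfect closure of $F(\xi)$ for the Gauss valuation with $v(\xi) = \tau$. The \emph{generic displacement} $\sigma = \sigma_\tau : F \to F_\tau$ is the isometric $k$-algebra homomorphism with $\sigma(u) = u(1+\xi)$. It induces maps $B^I_L \to B^I_{F_\tau}$ commuting with $\varphi$. Put
\[
\beta(y;s,\tau) = v_s(\sigma_\tau y - y).
\]
Specializing $\xi$ to $\xi_g$ shows that
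\begin{equation} \label{eq:orbit}
v_s(gy-y) \geq \beta(y;s,\tau) \qquad (g \in G[\tau]).
\end{equation}
\end{defn}

\begin{lemma} \label{L:variation}
For nonconstant $y \in B^I_L$ and $s \in I$, we have
\[
\beta(y;s,\tau) = \min_{n \in \ZZ} \{ v_s(D_n y) + s\tau p^{-n} \},
\]
and $\sigma y - y - \sum_n D_n(y) [\xi]^{1/p^n}$ has valuation strictly greater than $\beta(y;s,\tau)$. In particular,
\begin{equation} \label{eq:flat}
y = R_n(y) \quad \Longrightarrow \quad \beta(y;s,\tau) \geq v_s(y) + \log_p(s\tau) - n.
\end{equation}
\end{lemma}
\begin{proof}
We have $[1+\xi]^a = \sum_{b \geq 0} C(a,b) [\xi]^b$, where $b$ runs over $\ZZ[1/p]$ and $C(a,b) = \lim_N \binom{ap^N}{bp^N}$. Let $a \neq 0$ and $b>0$, and put $n = \max\{-v_p(a),-v_p(b)\}$. Then $v_p(C(a,b)) \geq v_p(p^n a)$ and $b \geq p^{-n}$. If $b = p^{-n}$, then $C(a,b) \in p^n a(1+p\ZZ_p)$ by Lucas's theorem. So each monomial of the difference has larger valuation than a monomial of the main sum. The monomials $\varpi^a [\xi]^b$ are orthogonal, which gives the first two claims. If $y = R_n(y)$, then $v_s(D_{n+j}y) \geq v_s(y)+j$ for all $j \in \ZZ$, and \eqref{eq:flat} follows from the inequality $X \geq \log_p X$.
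\end{proof}

We need a weak converse to \eqref{eq:orbit}. The first step of its proof is the way in which Berger--Rozensztajn \cite{br} use the Ax--Sen--Tate theorem.

\begin{lemma} \label{L:jackson}
Fix $s$, and suppose that $y \in B_L^{[s,s]}$ satisfies $v_s(gy-y) \geq m-c$ for all $m$ and all $g \in G_m$. Then $\beta(y;s,\tau) \geq \delta \sqrt{\log \tau}$ for some $\delta>0$ and all large $\tau$.
\end{lemma}
\begin{proof}
We first show that for each $A>0$ there are $\delta>0$ and $c$ with the following property: if $x \in \frako_F$ and $v(gx-x) \geq A$ for all $g \in G_m$, then $v(x-x') \geq \delta$ for some $x' \in E^{1/p^{dm+c}}$. Using Frobenius, we may assume that $A \geq v(p^\flat)$. Then $(x^{p^2})^\sharp$ is $G_m$-invariant modulo $p^3$. By Ax's lemma \cite{ax}, whose loss is $p/(p-1)^2 \leq 2$, it is congruent modulo $p$ to an integer of $L^{G_m}$. By \cite[\S 4.2]{wintenberger}, modulo a positive power of $p$ independent of $m$, these integers are generated over $W(k)$ by $(u^{1/p^{dm+c}})^\sharp$. This proves the claim.

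Next we show that there are $\delta>0$ and $c$ such that for $m \geq c$ and any real $A$,
\begin{equation} \label{eq:AS}
v_s(y') \geq A, \quad v_s(gy'-y') \geq A+1 \ \ (g \in G_m) \quad \Longrightarrow \quad v_s(y' - R_{dm+c}y') \geq A+\delta.
\end{equation}
The map $\sum p^i[x_i] \mapsto (x_i)$ identifies $\{v_s \geq A\}/\{v_s \geq A+1\}$, additively and equivariantly, with the direct sum of the subquotients $\{v \geq b_i\}/\{v \geq b_i+1/s\}$ of $F$, where $b_i = (A-i)/s$. Divide $x_i$ by $u^b$, where $b$ is the largest element of $p^{-n}\ZZ$ not exceeding $b_i$, and $n$ is large and fixed. For $m \geq c$, the quotient is $G_m$-invariant up to valuation $1/s$. The first paragraph applies to it and yields \eqref{eq:AS}.

Put $A_j = v_s(y)+j\delta$ and $n_0=0$, and suppose that $v_s(y-R_{n_j}y) \geq A_j$. By \eqref{eq:sen}, \eqref{eq:orbit} and \eqref{eq:flat}, we may apply \eqref{eq:AS} to $y-R_{n_j}y$ with some $m$ satisfying $dm \leq n_j + c(j+1)$. We obtain the same inequality for $j+1$, with $n_{j+1} \leq n_j + c(j+1)$. Thus $n_j \leq cj^2$. By \eqref{eq:flat} again, $\beta(y;s,\tau) \geq \min\{A_j, \log_p \tau - cj^2 - c\}$ for all $j$, and the lemma follows.
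\end{proof}

\section{Locally analytic vectors with parameters}
\label{sec:parameters}

At this stage we do not know that $B^I_L$ contains any nonconstant locally analytic vector. We first construct such vectors after adjoining auxiliary invariant variables.

\begin{defn}
Let $t = \log[\varepsilon]$ be the cyclotomic period. The ring $B^I_C/(t)$ is a finite product of copies of $C$, the projections being maps $\theta \circ \varphi^n$. In this section, $I$ is an interval of positive length whose endpoints are radii of zeros of $t$.

Let $M/K$ be a $p$-adic Lie extension containing $L$, with Lie algebra $\frakg_M$. By Sen \cite{sen-cont}, there is an element $\Theta_M \in \frakg_M \otimes C$ which induces the Sen operator of every representation of $\Gal(M/K)$. Moreover, the smallest $\QQ_p$-subspace whose $C$-span contains $\Theta_M$ is the Lie algebra of inertia. Let $\Omega^I_M \subset \frakg_M^* \otimes B^I_C$ be the module of forms whose image under each projection $\theta \circ \varphi^n$ kills $\Theta_M$.
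\end{defn}

\begin{lemma} \label{L:omega}
There is $\omega \in \varprojlim_I \Omega_L^I$ such that $\varphi^d \omega = p\omega$ and the forms $\omega_i = \varphi^i \omega$ $(0 \leq i<d)$ are a basis of each $\Omega^I_L$. The group $\calG_K$ preserves $\bigoplus_i W(\FF_q)\omega_i$.
\end{lemma}
\begin{proof}
The modules $\Omega_L^I$ define a subsheaf of $\frakg^* \otimes \calO$ of colength one on the Fargues--Fontaine curve. A global section is a $\QQ_p$-linear form killing $\Theta_L$, so it is zero. By the classification of vector bundles \cite{ff}, a bundle of rank $d$ and degree $-1$ with no sections is $\calO(-1/d)$. This gives $\omega$. The solutions of $\varphi^d \omega' = p\omega'$ form the simple isocrystal $\bigoplus_i W(\FF_q)[1/p]\,\omega_i$. Its $\varphi$-stable lattices form a chain indexed by $\ZZ$, on which the compact group $\calG_K$ must act trivially.
\end{proof}

The expansions in the next proof follow Berger--Colmez \cite{bc} and Berger \cite{berger-la}.

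\begin{prop} \label{P:cyclotomic}
Put $M = L(\mu_{p^\infty})$ and $B = B^I_M$.
\begin{enumerate}
\item[(a)]
The ring $B^{\la}$ is dense in $B$, and the forms $dy$ for $y \in B^{\la}$ lie in $\Omega^I_M$ and generate it.
\item[(b)]
For each $m$ there are a smooth affinoid $\QQ_p$-algebra $\calO$ of dimension $\dim \frakg_M$, an integer $m'$, and a continuous homomorphism from $\calO$ to the $G_{m'}$-analytic vectors of $B$, whose image contains all $G_m$-analytic vectors.
\end{enumerate}
\end{prop}
\begin{proof}
By a \emph{cyclotomic annulus} we mean one of the rings $\mathbf{B}^I_{K',n}$ of \cite[\S 3]{berger-la}, with $K' \subset M$ finite over $K$ and $n \gg 0$. These are smooth affinoid algebras of dimension one, and their union is dense in $B$. For fixed $K'$, their union is the ring of locally analytic vectors of $B^I_{K'(\mu_{p^\infty})}$ \cite[Theorem~4.4]{berger-la}. Let $\chi \in \frakg_M^*$ be the differential of the cyclotomic character and let $\frakh$ be its kernel. The images under the maps $\theta \circ \varphi^n$ of an element of a cyclotomic annulus are algebraic, so its differential lies in $tB\chi$.

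By Ado's theorem, $\Gal(M/K)$ has a representation $\rho$ which is faithful on $\frakg_M$. Let $U$ be the matrix, in a basis of $\rho$, of a basis of its overconvergent $(\varphi,\Gamma)$-module \cite{cc}, transported to $I$ by a power of $\varphi^{-1}$. Then $U$ is invertible over $B^{\la}$, and
\[
dU \cdot U^{-1} = -\rho + \chi \cdot U N U^{-1},
\]
where $N$ is the matrix of the infinitesimal action of $\Gamma$. Each $\theta \circ \varphi^n$ carries $UNU^{-1}$ to the Sen operator $\rho(\Theta_M)$, and $\chi(\Theta_M) = 1$. So the entries of $dU$ lie in $\Omega_M^I$ and span the annihilator of $\Theta_M$ at each zero of $t$. Together with $dt = t\chi$, they generate a module which also contains $t\frakg_M^*$, and which therefore equals $\Omega^I_M$.

Choose a matrix $U_0$ over a cyclotomic annulus close to $U$. Apply a linear retraction onto $\rho(\frakh)$ to $-UU_0^{-1}$. The result is an element $Y \in \frakh \otimes B^{\la}$ with $X(Y)$ close to $X$ for $X \in \frakh$. Hence there are commuting derivations $\partial_j \in B^{\la} \otimes \frakh$ dual to the coordinates $Y_j$ of $Y$. We may assume $m$ so large that they act on the $G_m$-analytic vectors. Choose $a$ such that the operators $p^{a|\mu|}\partial^{[\mu]}$ on that space tend to $0$. Choose $Y'$ over a cyclotomic annulus with $Y-Y' = O(p^{a})$. Then every $G_m$-analytic $y$ has an expansion
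\begin{equation} \label{eq:expansion}
y = \sum_\nu y_\nu (Y-Y')^\nu, \qquad y_\nu = \sum_\mu \binom{\mu+\nu}{\nu} (Y'-Y)^\mu\, \partial^{[\mu+\nu]} y,
\end{equation}
which converges in the $G_{m''}$-analytic vectors for some $m''$ independent of $y$. The $y_\nu$ are killed by $\frakh$. By Berger's theorem and the Baire category theorem, the Banach space of $G_{m''}$-analytic vectors killed by $\frakh$ lies in a single cyclotomic annulus $\calO_1$. So we may take $\calO = \calO_1\langle Y'' \rangle$ with $Y'' \mapsto (Y-Y')/p^a$. The expansion also shows that $dy \in \Omega_M^I$.
\end{proof}

\begin{defn}
A \emph{parameter algebra} is given by a finite tuple $b$ of elements of $B^I_L$, called its \emph{center}, and an integer $a$. For $M \supset L$ we put
\[
\calB_M = B^I_M \langle (W-b)/p^a \rangle,
\]
with the Gauss extensions of the valuations $v_s$. Galois elements close to $1$ act on this ring with $W$ fixed, and for $\tau \gg 0$ we extend $\sigma_\tau$ with $W$ fixed. We allow the empty tuple.
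\end{defn}

\begin{lemma} \label{L:taylor}
For $y \in \calB_L^{\la}$ we have $dy \in \bigoplus_i \calB_C\, \omega_i$. Suppose that the differentials of $x_0,\dots,x_{d-1} \in \calB_L^{\la}$ form a basis of this module. Then the formula $dy = \sum_i \partial_i(y)\,dx_i$ defines commuting derivations of $\calB_L^{\la}$, which are bounded on the $G_m$-analytic vectors for $m \gg 0$. For each $y \in \calB_L^{\la}$ we have
\begin{align}
\exp(X)y &= \sum_\mu \partial^{[\mu]}(y)\, (\exp(X)x-x)^\mu && \text{as power series in } X \in \frakg, \label{eq:formal} \\
\sigma_\tau y &= \sum_\mu \partial^{[\mu]}(y)\, (\sigma_\tau x-x)^\mu && \text{for } \tau \gg 0. \label{eq:taylor}
\end{align}
\end{lemma}
\begin{proof}
Let $M$ and $B$ be as in Proposition~\ref{P:cyclotomic}, and choose a tuple $b'$ in $B^{\la}$ close to $b$. In the variables $(W-b')/p^a$, the group action differs from the action on coefficients by a small analytic translation. Hence
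\[
y = \sum_\nu y_\nu \, ((W-b')/p^a)^\nu,
\]
where the $y_\nu$ tend to $0$ in the $G_m$-analytic vectors of $B$ for some $m$. The first assertion now follows from Proposition~\ref{P:cyclotomic}(a).

Multiplication and division by $t$ preserve analytic vectors and are bounded, since $t$ is an eigenvector which generates a closed ideal. The Jacobian determinant of $x$ in a basis of $\frakg$ is $t$ times a unit, so $t\partial_i \in \calB_M^{\la} \otimes \frakg$. This gives boundedness. The commutators of the $\partial_i$ kill $x$ and so vanish. Formula \eqref{eq:formal} is the chain rule for $X = \sum X(x_i)\partial_i$.

To prove \eqref{eq:taylor}, choose $m$ and $b'$ as above for $y$ and the $x_i$ at once, with $b'$ being $G_m$-analytic. Take $\calO$ as in Proposition~\ref{P:cyclotomic}(b), and fix $s \in I$. The map from $\calO$ to the completion of the fraction field of $B$ for $v_s$ is a point $\iota$ of a smooth space. The orbit map $X \mapsto \iota \circ \exp(X)$ is \'etale at $X=0$, because its differential is injective by Proposition~\ref{P:cyclotomic}(a) (for $m$ large) and the dimensions agree. So, over any larger complete field, every point close to $\iota$ has the form $\iota \circ \exp(X)$ with $X$ small.

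By Hensel's lemma, for large $\tau$ the map $\sigma_\tau$ extends to any given finite extension of $F$ as a map close to the inclusion. Extend it further to the tilt of $\widehat{M}$, with values in a completed algebraic closure of $F_\tau$. In this way we can make the point $\sigma_\tau \circ \iota$ tend to $\iota$ as $\tau \to \infty$. Thus $\sigma_\tau = \exp(X_\tau)$ on the image of $\calO$, with $X_\tau \to 0$. The same equality then holds on $y$ and the $x_i$. Now \eqref{eq:formal} gives \eqref{eq:taylor} in the completion for $v_s$. Both sides converge on all of $I$ for large $\tau$, so they agree there.
\end{proof}

In what follows, to \emph{enlarge} $L$ means to replace it by its compositum with a finite Galois extension of $K$. This changes neither $\frakg$ nor $\omega$.

\begin{prop} \label{P:slice}
\begin{enumerate}
\item[(a)]
After enlarging $L$, there are a parameter algebra and an element $x \in \calB_L^{\la}$ such that $dx = \omega + \sum_i O(p^2)\,\omega_i$.
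\item[(b)]
Let $T$ be a representation of $\calG_K$ on a finite free $\ZZ_p$-module with a chosen basis. After enlarging $L$, there are a parameter algebra and locally analytic vectors in $(T \otimes \calB_C)^{\calG_L}$ whose matrix is $1+O(p^2)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $M = L(\mu_{p^\infty})$. After enlarging $L$, any finitely many elements of $B^I_C$ can be approximated as closely as we like by variables $W_j$ of a parameter algebra. Since $dW_j=0$, Proposition~\ref{P:cyclotomic}(a) shows that any element of $\Omega^I_M$ can be approximated by $dy$, where $y = \sum_j W_j y_j \in \calB_M^{\la}$. In the same way, using \cite{cc}, any element of $T$ can be approximated by a locally analytic vector $y$ of $(T \otimes \calB_C)^{\calG_M}$. If $M/L$ is finite we are done.

Otherwise, let $\nabla$ span the kernel of $\frakg_M \to \frakg$. It is not proportional to $\Theta_M$, because $\Theta_L \neq 0$. So some form in $\Omega^I_M$ takes the value $1$ on $\nabla$, and we can fix $f \in \calB_M^{\la}$ with $\nabla f = 1+O(p)$. Put $\partial = (\nabla f)^{-1}\nabla$. Given $y$ as above, the analytic norms of the $\partial^{[n]}y$ grow at most exponentially. Enlarge $L$, shrink the parameter polydisc, and add a variable $W'$, so that $W'-f$ is as small as we like. Then
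\[
y^\natural = \sum_{n \geq 0} (W'-f)^n\, \partial^{[n]}y
\]
is locally analytic and killed by $\nabla$. After one more enlargement of $L$, it is fixed by $\calG_L$. Moreover, $y^\natural$ is as close as we like to $y$, and $dy^\natural$ is as close as we like to $dy - \partial(y)\,df$. This proves (b). It also proves (a), because $\omega(\nabla)=0$ makes $\partial(y)$ small when $dy$ is close to $\omega$.
\end{proof}

\section{The variation of a primitive}
\label{sec:variation}

\begin{hypothesis} \label{H:large}
From here through \S\ref{sec:frobenius}, assume that $d \geq 2$. Fix a radius $s_0$ of a zero of $t$ and put $s_l = q^{-l}s_0$. We call $L$ \emph{large} if Proposition~\ref{P:slice}(a) holds for $I = [s_3,s_{-1}]$ without enlarging $L$. This property persists under enlargement. In \S\ref{sec:variation} and \S\ref{sec:charts}, we assume that $L$ is large and fix $x$ as in that proposition. Moving the center $b$ slightly, we may assume that its entries are finite sums of monomials $c_a\varpi^a$. Put $y = x(b) \in B_L^I$.
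\end{hypothesis}

Define
\[
h(\lambda) = \min_{m \in \ZZ} \{ m + q^{-m}\lambda \} \qquad (\lambda>0).
\]
This is an increasing homeomorphism onto the real line. It satisfies $h(q\lambda) = h(\lambda)+1$, and $h(\lambda) = \lambda$ for $1/(q-1) \leq \lambda \leq q/(q-1)$.

\begin{prop} \label{P:variation}
One can choose the uniformizer $u$ so that, for some constant $c_0$ and all $\tau \gg 0$,
\begin{align*}
\beta(y;s,\tau) &= h(s(\tau+c_0)) && (s \in [s_3,s_{-1}]), \\
\beta(\varphi^d y - py;s,\tau) &\geq h(s(\tau+c_0)) + 2 && (s \in [s_3,s_0]).
\end{align*}
\end{prop}
\begin{proof}
By \eqref{eq:flat}, $\sigma_\tau b - b$ has valuation at least $\log_p \tau - c$, and $gb-b = O(p^{dm-c})$ for $g \in G_m$. Since $d \geq 2$, it follows that
\begin{equation} \label{eq:lipschitz}
gy - y = \langle dx(b), \log g \rangle + O(p^{2m-c}) \qquad (g \in G_m).
\end{equation}
Write $f(s) = \beta(y;s,\tau)$. As $dx(b) \neq 0$, formulas \eqref{eq:sen}, \eqref{eq:orbit} and \eqref{eq:lipschitz} give $f(s) \leq \log_q \tau + c$. In particular, the displacement of $b$ is negligible compared with that of $y$.

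On $[s_3,s_0]$, the elements $x_i = \varphi^i x$ satisfy the hypothesis of Lemma~\ref{L:taylor} in a common parameter algebra. The differential of $\varphi^d x - px$ has coefficients $O(p^2)$. So \eqref{eq:taylor}, evaluated at the center, gives for $\tau \gg 0$
\begin{equation} \label{eq:almost}
\beta(\varphi^d y - py;s,\tau) \geq 2 + \min_{0 \leq i<d} f(p^i s) \geq 2 + \min\{f(s),f(qs)\}.
\end{equation}
The displacements of $\varphi^d y$ and $py$ have valuations $f(qs)$ and $f(s)+1$, so \eqref{eq:almost} forces $f(qs) = f(s)+1$. The function $f$ is concave and piecewise linear, and the constant terms of its linear pieces are integers which increase at each break. It therefore has exactly one break in each period, and
\begin{equation} \label{eq:nu}
\beta(y;s,\tau) = h(s\nu(\tau)) \qquad (s \in [s_3,s_{-1}])
\end{equation}
for some $\nu(\tau)>0$.

Given $\tau$, choose $s$ such that $h$ is linear near $s\nu(\tau)$. Comparing \eqref{eq:nu} with Lemma~\ref{L:variation}, we see that $\nu$ is concave and piecewise linear, with slopes in $p^{\ZZ}$. We claim that the slope $\nu'$ is eventually constant.

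If not, then $\nu(\tau)/\tau \to 0$, so $\beta(y;s,\tau) - \log_q \tau \to -\infty$ uniformly in $s$. By \eqref{eq:sen} and \eqref{eq:lipschitz}, for every large integer $\tau$ we then have
\[
v_s(gy-y) > \beta(y;s,\tau) \qquad (g \in G[\tau]).
\]
Choose $s$ for this $\tau$ as before. Let $n_1 \leq n_2$ be the extreme indices attaining the minimum in Lemma~\ref{L:variation}. The terms of minimal valuation in $\sigma y - y$ define a polynomial of degree $p^{n_2-n_1}$ in $[\xi]^{1/p^{n_2}}$ over the graded ring of $v_s$, which is a domain. By the last display, this polynomial vanishes at $\xi = 0$ and at $\xi = \xi_g$ whenever $i(g)=\tau$. Distinct classes in $G[\tau]/G[\tau+1]$ give distinct roots. Therefore
\[
\nu'(\tau^-)/\nu'(\tau^+) = p^{n_2-n_1} \geq [G[\tau]:G[\tau+1]].
\]
By \eqref{eq:sen}, it follows that $\nu'(\tau) \leq c/\tau$. Hence $\nu(\tau) \leq c\log\tau$ and $\beta(y;s,\tau) \leq c\log\log\tau$. This contradicts Lemma~\ref{L:jackson}, which applies by \eqref{eq:lipschitz}.

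So $\nu(\tau) = p^j\tau + c$ for large $\tau$. Replacing $u$ by $u^{p^j}$ replaces $\xi$ by $\xi^{p^j}$ and makes $j=0$. Both assertions now follow from \eqref{eq:almost} and \eqref{eq:nu}.
\end{proof}

\section{Coordinates near the boundary}
\label{sec:charts}

\begin{defn} \label{D:V}
For a locally analytic vector $f$, let $\Tay(f) = \sum_\mu f_\mu \zeta^\mu$ be the series $\exp(X)f$, written in the linear coordinates $\zeta_i = \omega_i(X)$. Its coefficients lie in $B^I_C[1/t]$. For such a series put
\[
V^\lambda_s\Big(\sum_\mu f_\mu \zeta^\mu\Big) = \inf_\mu \{ v_s(f_\mu) + \lambda|\mu| \}, \qquad V_s = V_s^{1/2}.
\]
Define $V_s^+$ like $V_s$, but omitting $\mu=0$. We write $V_s(f)$ for $V_s(\Tay f)$, and so on. For fixed $f$ and $I$, the quantity $V_s^\lambda(f)$ is bounded below on $I$ once $\lambda$ is large. By Lemma~\ref{L:omega},
\begin{equation} \label{eq:V}
V^\lambda_s(gf) = V^\lambda_s(f), \qquad V^\lambda_s(\varphi f) \geq V^\lambda_{ps}(f), \qquad V^\lambda_s(\varphi^d f) = V^{\lambda+1}_{qs}(f),
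\end{equation}
and the same holds with $\mu=0$ omitted. These definitions do not require $L$ to be large. They apply also to vectors in $T \otimes B^I_C$, using a basis of $T$.
\end{defn}

Choose $u$ as in Proposition~\ref{P:variation}. Put $I_l = [s_{l+2},s_l]$ and $J_l = I_{l-1} \cap I_l = [s_{l+1},s_l]$. Define $\kappa$ and $\epsilon>0$ by
\[
\kappa = \frac{q(p-1)}{p(q-1)} > \half, \qquad \half + 4\epsilon = \min\{\kappa, \tfrac23\}.
\]
The symbol $o(1)$ refers to $l \to \infty$, uniformly for $s \in I_l$.

\begin{lemma} \label{L:chart}
For $l \gg 0$, there are a unit $\vartheta_l \in B_L^{I_l}$ with $v_s(\vartheta_l) = c_0 s$, and locally analytic vectors $\bx_l = (w_l,z_{l,1},\dots,z_{l,d-1})$ in $B_L^{I_l}$, with the following properties for $s \in I_l$.
\begin{enumerate}
\item[(a)]
With respect to $V_s$,
\[
\vartheta_l\,(\Tay(w_l)/\varpi - 1) = \zeta_0 + O(p^{1/2+3\epsilon}), \qquad \Tay(z_{l,i}) = \zeta_i + O(p^{1/2+3\epsilon}).
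\]
\item[(b)]
If $s\tau = q/(q-1)$, then $\beta(w_l;s,\tau) \geq q/(q-1) - \epsilon$.
\item[(c)]
If $s \in J_l$, then $V_s(\bx_l - \bx_{l-1}) \geq \half + 2\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y_i = p^{-l}\varphi^{dl+i}(y)$ for $0 \leq i<d$. For fixed $\lambda>0$ and $l \gg 0$, Proposition~\ref{P:variation} with $\tau = \lambda/s$ gives
\begin{equation} \label{eq:legendre}
\min_n \{v_s(D_n y_i) + \lambda p^{-n}\} = h(p^i(\lambda + c_0 s)).
\end{equation}
Put $\vartheta_l = D_0(y_0)$. Letting $\lambda$ vary near $1/2$, we find that $v_s(\vartheta_l) = c_0 s$. This holds on a neighborhood of $I_l$, so $\vartheta_l$ is a unit. The second part of Proposition~\ref{P:variation} shows in the same way that
\begin{equation} \label{eq:theta}
v_s(\vartheta_l - \vartheta_{l-1}) \geq 1 - o(1) \qquad (s \in J_l).
\end{equation}

Write $R_0(y_i) = f_i(\varpi)$, where $f_i = \sum_{a \in \ZZ} c_a \pi^a$. Taking $\lambda = q/(q-1)$ in \eqref{eq:legendre} gives $v_s(D_n y_i) \geq \kappa - o(1)$ for $n \geq 1$. Hence
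\[
v_s(y_i - f_i(\varpi)) \geq \kappa - o(1).
\]
For $j \geq 1$, the coefficient of $Y^j$ in $f_i(\varpi(1+Y))$ is $f_{i,j} = \sum_a c_a \binom{a}{j}\varpi^a$. If $e = \min\{v_p(a),v_p(j)\}$, then $v_p\binom{a}{j} \geq v_p(p^{-e}a)$ and $p^e \leq j$. Comparing with $D_{-e}(y_i)$ and taking $\lambda = 1/3$ in \eqref{eq:legendre}, we get
\[
v_s(f_{i,j}) + j/2 \geq h(p^i/3) + j/6 - o(1).
\]
As $q \geq 4$, the right side is at least $2/3 - o(1)$ unless $(i,j) = (0,1)$. In that case $f_{0,1} = \vartheta_l$.

Now let $\pi$ range over the disc $\pi = \varpi(1+Y/\vartheta_l)$, $v(Y) \geq 1/2$. The center $\varphi^{dl+i}(b)$ is a tuple of Laurent polynomials in $\varpi^{p^{dl-c}}$. Replacing $\varpi$ by $\pi$ in them changes them by $O(p^{dl-c})$. Let $\hat{y}_i(\pi)$ be the value of $p^{-l}\varphi^{dl+i}(x)$ at the resulting point. Then $\hat{y}_i(\pi) = y_i + O(p^{(d-1)l-c})$. For the action which fixes $\pi$, the coefficient of $\zeta^\mu$ in $\Tay(\hat{y}_i)$ is $O(p^{(l-c)|\mu|-l})$ when $\mu \neq 0$, and the linear part is $\zeta_i + O(p^2)$. Putting $\Psi_i = \hat{y}_i - f_i$, we obtain for $l \gg 0$
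\[
\Tay(\Psi_0) = \zeta_0 - Y + O(p^{1/2+3\epsilon}), \qquad \Tay(\Psi_i) = \zeta_i + O(p^{1/2+3\epsilon}) \quad (i \geq 1),
\]
for the Gauss valuation in which $Y$ and the $\zeta_i$ have weight $1/2$.

By Hensel's lemma, $\Psi_0$ has a unique zero $w_l$ in the disc. Put $z_{l,i} = \Psi_i(w_l)$. For $g$ near $1$, the element $g(w_l)$ is the unique zero of $g(\Psi_0)$. So Hensel's lemma over the ring of analytic functions on $G_m$ shows that $\bx_l$ is locally analytic. Applied over the ring of bounded series in $\zeta$, it gives (a). Then (c) follows from (a) and \eqref{eq:theta}.

For (b), note that $\sigma w_l$ also lies in the disc, on which $f_0$ is an isometry in the variable $Y$. Since $f_0(w_l) = y_0 + O(p^2)$, we have $f_0(\sigma w_l) - f_0(w_l) = \sigma y_0 - y_0 + O(p^2)$. This has valuation at least $q/(q-1) - o(1)$ by \eqref{eq:legendre}.
\end{proof}

\begin{defn}
Let $\calL(J)$ be the ring of locally analytic $f \in B^J_L$ for which $V_s(f)$ is bounded below on $J$. Let $\calP(J)$ be the ring of series $f = \sum_\nu f_\nu(\pi) Z^\nu$ in $Z_1,\dots,Z_{d-1}$ with the following properties: each $f_\nu$ is a Laurent series over $W(k)[1/p]$ converging for $v_p(\pi) \in J$, and
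\[
V_s(f) := \inf_\nu \{v_s(f_\nu(\varpi)) + |\nu|/2\}
\]
is bounded below on $J$.
\end{defn}

\begin{prop} \label{P:structure}
For $l \gg 0$ and $J \in \{I_l,J_l,J_{l+1}\}$, the map $f \mapsto f(\bx_l)$ is an isomorphism $\calP(J) \to \calL(J)$ preserving each $V_s$.
\end{prop}
\begin{proof}
Write $\bx_l = (w,z)$ and $\lambda_s = \half - c_0 s$. Since $v_s(z) \geq \half+3\epsilon$, the series $f(w,z)$ converges in the $G_m$-analytic vectors for large $m$. By Lemma~\ref{L:chart}(a), the substitution $\zeta \mapsto (\Tay(w)/\varpi - 1, \Tay(z))$ is an isomorphism between the open polydiscs with weights $(\half,\dots,\half)$ and $(\lambda_s,\half,\dots,\half)$. Hence $V_s(f(w,z)) = V_s(f)$.

Let $y' \in \calL(J)$. By Lemma~\ref{L:chart}(a), we may apply Lemma~\ref{L:taylor} to $(w,z)$, and \eqref{eq:formal} gives
\[
V_s(y') = \inf_{j,\nu} \{ v_s(w^j \partial_w^{[j]} \partial_z^{[\nu]} y') + j\lambda_s + |\nu|/2 \}.
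\]
For $m$ large, the $G_m$-analytic valuation of a $G_m$-analytic vector is at least $\inf_J V_s$. So the expansion \eqref{eq:expansion}, with $z$ in place of $Y-Y'$, converges in the $G_m$-analytic vectors. It gives $y' = \sum y'_\nu z^\nu$ with $\partial_z y'_\nu = 0$ and $V_s(y'_\nu) \geq V_s(y') - |\nu|/2$.

It remains to show that if $\partial_z y' = 0$, then $y'$ is a Laurent series in $w$. The map $f(\varpi) \mapsto R_0(f(w))$ on Laurent series differs from the identity by a contraction, so it is bijective. We may therefore assume that $R_0(y') = 0$, and we must prove that $y'=0$.

Put $P(Y) = \sum_j w^j \partial_w^{[j]}(y')\, Y^j$. By \eqref{eq:taylor}, we have $\sigma y' = P(\sigma w/w - 1)$ for $\tau \gg 0$. Both sides are series in fractional powers of $[\xi]$ whose coefficients do not depend on $\tau$. So the equality holds for $v_s$ whenever $v_s(\sigma w/w-1) > \lambda_s$.

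First take $\lambda = s\tau$ with $\lambda_s < \lambda < \half+2\epsilon$. Then $\sigma w/w - 1$ equals $[\xi]$ up to terms of larger valuation. So the Gauss valuation of $P$ with weight $\lambda$ equals $v_s(\sigma y') = v_s(y')$. Letting $\lambda \to \lambda_s$ gives $V_s(y') = v_s(y')$.

Next take $s\tau = q/(q-1)$. By Lemma~\ref{L:chart}(b),
\[
\beta(y';s,\tau) \geq v_s(y') + q/(q-1) - \half - 2\epsilon.
\]
By Lemma~\ref{L:variation}, $v_s(D_n y') \geq v_s(y') + \kappa - \half - 2\epsilon \geq v_s(y') + 2\epsilon$ for all $n \geq 1$. Since $R_0(y')=0$, every monomial of $y'$ occurs with a unit factor in one of these $D_n(y')$. Hence $y'=0$.
\end{proof}

\begin{lemma} \label{L:cousin}
Fix $l_0 \gg 0$ and a real number $A$. Given $y_l \in \calL(J_l)$ for $l>l_0$, with $V_s(y_l) \geq A$ on $J_l$, there are $\eta_l \in \calL(I_l)$ for $l \geq l_0$, with $V_s(\eta_l) \geq A$ on $I_l$ and $\eta_l - \eta_{l-1} = y_l$.
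\end{lemma}
\begin{proof}
We first solve the same problem for the rings $\calP$, one monomial $\pi^j Z^\nu$ at a time. Let $a_l$ be the coefficient of this monomial in the $l$-th datum. If $j \leq 0$, take $b_l = \sum_{n \leq l} a_n$. If $j>0$, these partial sums are bounded in the locally compact field $W(k)[1/p]$, and we subtract one of their limit points from all of them. In the first case $v_p(b_l) \geq \inf_{n \leq l} v_p(a_n)$, and in the second $v_p(b_l) \geq \inf_{n>l} v_p(a_n)$. Thus the $b_l$ are the coefficients of series $H_l \in \calP(I_l)$ with $V_s(H_l) \geq A$ and with the required differences.

Apply this to the expansions of the $y_l$ in terms of $\bx_l$, and put $\eta_l = H_l(\bx_l)$. The remaining error is $H_{l-1}(\bx_l) - H_{l-1}(\bx_{l-1})$, which has $V_s \geq A+\epsilon$ by Lemma~\ref{L:chart}(c). Now iterate.
\end{proof}

\section{Bounded analytic vectors}
\label{sec:bounded}

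We no longer assume that $L$ is large.

\begin{defn}
Let $\calA_L$ be the set of locally analytic $y \in \tA^\dagger_L$ with $\liminf_{s \to 0} V_s^+(y) \geq \half$. It is a local ring, whose units are the elements with nonzero image in $F$. By \eqref{eq:V}, it is stable under $\varphi$ and $G$. For $y \in \calA_L$, both $\varphi^d y$ and $y^q$ have $\liminf V_s^+ \geq 3/2$, so
\begin{equation} \label{eq:delta}
(\varphi^d y - y^q)/p \in \calA_L.
\end{equation}
Put $\Omega_0 = \bigoplus_i \tA^\dagger_C\, \omega_i$.
\end{defn}

\begin{defn} \label{D:series}
For a series $f = \sum c_{j,\nu}\pi^j Z^\nu$ over $W(k)[1/p]$ and $r \geq 0$, put
\[
v_{r,\lambda}(f) = \inf \{ v_p(c_{j,\nu}) + js + \lambda|\nu| : 0 \leq s \leq r \}.
\]
For $r>0$, this is the valuation attached to the supremum norm on the region
\[
U(r,\lambda) = \{ 0 < v_p(\pi) < r,\ v_p(Z_i) > \lambda \}.
\]
Let $f^{<0}$ (resp.\ $f^{\leq 0}$) be the sum of the terms of $f$ with $v_p(c_{j,\nu})<0$ (resp.\ $\leq 0$). The following facts are checked on monomials.
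\begin{enumerate}
\item[(i)]
If $f$ is bounded on some $U(r,\lambda)$, then $v_{r,\lambda}(f) \to v_{0,\lambda}(f)$ as $r \to 0$.
\item[(ii)]
The ring $\calS$ consists of the series over $W(k)$ which are bounded on some $U(r,\lambda)$. For any $\lambda>0$, such a series is bounded on $U(r,\lambda)$ once $r$ is small.
\item[(iii)]
We have $v_{qr,q\lambda}(f^{\leq 0}) \geq q\, v_{r,\lambda}(f)$.
\end{enumerate}
By the geometric series, $\calS$ is local with maximal ideal $(p,Z)$. We write $\bA^\dagger$ for its subring of series in $\pi$ alone.
\end{defn}

\begin{prop} \label{P:coordinates}
There is a tuple $\bx = (w,z_1,\dots,z_{d-1})$ in $\calA_L$ with the following properties.
\begin{enumerate}
\item[(a)]
Its image in $F^d$ is $(u,0,\dots,0)$ for a uniformizer $u$, and $d\bx$ is a basis of $\Omega_0$.
\item[(b)]
Every element of $\calA_L$ has the form $f(\bx)$, where $f$ is bounded on $U(r,\lambda)$ for each $\lambda>\half$ and small $r$, and the coefficients of $f$ satisfy $v_p(c_{j,\nu}) \geq \min\{0,(1-|\nu|)/2\}$.
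\end{enumerate}
\end{prop}
Note that (a) makes $f \mapsto f(\bx)$ injective on functions on $U(r,\lambda)$ for $\lambda<1$. Indeed, if $f(\bx)=0$, then all partial derivatives of $f$ vanish at $\bx$.
\begin{proof}
Suppose first that $L$ is large. Apply Lemma~\ref{L:cousin} to the differences $\bx_l - \bx_{l-1}$, with $A = \half+2\epsilon$. The corrected tuples glue to a tuple $\bx$, which lies in $\calA_L$ and satisfies (a) by Lemma~\ref{L:chart}(a) and Remark~\ref{R:standard}(a). Evaluation at $\bx$ differs from evaluation at $\bx_l$ by an operator which raises $V_s$ by $\epsilon$. So Proposition~\ref{P:structure} holds for $\bx$ as well, and the expansions on the various $I_l$ agree.

Hence each $y \in \calA_L$ is $f(\bx)$, with $f$ bounded on some $U(r,\half)$ and $v_{0,1/2}(f) \geq 0$. The constant term $f_0$ lies in $\bA^\dagger$, and $y - f_0(w)$ is an element of $\calA_L$ divisible by $p$ in $\tA^\dagger_L$. It therefore has $\liminf V_s \geq \half$, which means that $v_{0,1/2}(f-f_0) \geq \half$. This proves (b).

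In general, let $L'$ be a large enlargement of $L$, with tuple $(w',z')$, and put $H = \Gal(L'/L)$. Then $\calA_L = \calA_{L'}^H$, and $H$ acts faithfully on the residue field $E'$ of $\calA_{L'}$. So $\calA_{L'}$ has an element of trace $1$, and taking $H$-invariants is exact on semilinear $\calA_{L'}$-modules. The map $y \mapsto dy \bmod p$ sends the maximal ideal $\frakm$ of $\calA_{L'}$ linearly onto the $E'$-span of the $dz_i'$. By Hilbert's theorem 90, there are $z_i \in \frakm^H$ which map to a basis of this span. There is also $w \in \calA_L$ lifting a uniformizer of $E = (E')^H$. As $E'/E$ is separable, (a) holds for $\bx = (w,z)$.

Fix $\lambda \in (\half,1)$. After a linear change of the $z'_i$, the expansions of $w$ and $z$ in terms of $(w',z')$ are
\[
f_0(\pi) + O(p^{1/2}), \qquad Z + O(p^{\lambda+\delta})
\]
with respect to $v_{0,\lambda}$, for some $\delta>0$. Lift a basis $1 = \bar{a}_1,\dots,\bar{a}_n$ of $E'/E$ to overconvergent series $a_j(\pi)$, with $a_1 = 1$. The substitution $\pi \mapsto f_0(\pi)$ is a finite \'etale extension of the rings $\bA^\dagger$, of some ramification index $e$ modulo $p$. So for small $r$, the map $(F_j) \mapsto \sum_j a_j F_j(f_0(\pi),Z)$ is a bijection from tuples of bounded functions on $U(er,\lambda)$ to bounded functions on $U(r,\lambda)$, which changes valuations by at most $cr$. Substituting the full expansions of $(w,z)$ for $(f_0(\pi),Z)$ perturbs this map by an operator that raises valuations by a fixed positive amount. So the perturbed map has the same two properties.

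Thus every $y \in \frakm^H$ equals $\sum_j a_j(w') F_j(\bx)$ with $v_{0,\lambda}(F_j) \geq \half$. The matrix of $H$-conjugates of the $a_j(w')$ is invertible, so $y = F_1(\bx)$. Letting $\lambda \to \half$ gives (b) for $y$. Finally, $\calA_L = \bA^\dagger(w) + \frakm^H$.
\end{proof}

\begin{prop} \label{P:descent}
For every $T$, the module $\tilde{D}(T)$ has a locally analytic basis in which the matrix of $\varphi^d$ is invertible over $\calA_L$.
\end{prop}
\begin{proof}
Let $D_L$ be the $\calA_L$-module of locally analytic $y \in \tilde{D}(T)$ with $\liminf V_s^+(y) \geq \half$. It is stable under $\varphi$. It suffices to show that it is free on a basis of $\tilde{D}(T)$. By Hilbert's theorem 90, as in the previous proof, we may enlarge $L$. So we assume that $L$ is large and that Proposition~\ref{P:slice}(b) holds on $I_0$.

The locally analytic vectors are dense in $B_L^{I_0}$, because $\varphi^{-n}(w)^{ap^n} \to \varpi^a$ for each $a \in \ZZ[1/p]$. Substitute for $W$ a locally analytic tuple close to the center. We obtain locally analytic vectors in $(T \otimes B^{I_0}_C)^{\calG_L}$ with matrix $U_0 = 1+O(p^2)$. Put $U_l = \varphi^{dl}(U_0)$. By \eqref{eq:V}, for $l \gg 0$ we have $\Tay(U_l) = 1 + O(p^2)$ with respect to $V_s$ on $I_l$. So $U_{l-1}^{-1}U_l = 1+Y_l$, where $Y_l$ has entries in $\calL(J_l)$ and $V_s(Y_l) \geq 2$.

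Write $Y_l = \eta_l - \eta_{l-1}$ by Lemma~\ref{L:cousin}, and replace $U_l$ by $U_l(1-\eta_l)$. This doubles the lower bound for $V_s(Y_l)$. In the limit, the $U_l$ glue to a matrix $U$ with $\Tay(U) = 1+O(p^2)$ for all small $s$. By Remark~\ref{R:standard}(a), its columns are a basis of $\tilde{D}(T)$. By the estimate on $\Tay(U)$, they are also a basis of $D_L$.
\end{proof}

\section{Absolute Frobenius lifts}
\label{sec:frobenius}

The series in Proposition~\ref{P:coordinates} may have denominators. We remove them using Definition~\ref{D:series}(iii), by a nonlinear version of the iteration in \cite[Lemma~6.1.1]{kedlaya-slopes}.

Write $\bX = (\pi,Z)$, and let $\bX^q$ be its componentwise power. For a series $f$, let $f^*$ be obtained by applying $\varphi^d$ to the coefficients. A tuple $\Phi_0 \in \bX^q + p\calS^d$ is called a \emph{good lift} if the matrix $J = p^{-1}\,\partial \Phi_0/\partial \bX$ is invertible over $\calS$. In that case
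\begin{equation} \label{eq:good}
\Phi_0(\bX+\xi) = \Phi_0(\bX) + pJ\xi + \xi^q + p\,(\text{terms of degree} \geq 2 \text{ in } \xi).
\end{equation}
The coefficients of the last terms lie in $\calS$. For any $\delta>0$ and small $r$, those of degree $n$ have $v_{r,\lambda} \geq -n\delta$, by Definition~\ref{D:series}(i),(ii) and the Cauchy inequalities.

\begin{prop} \label{P:normal}
Let $\bx$ be as in Proposition~\ref{P:coordinates}. For small $r$, there is an automorphism $\psi = \bX + O(p^{7/8})$ of $U(r,\frac34)$ such that $\bx' = \psi(\bx)$ satisfies $\varphi^d(\bx') = \Phi(\bx')$ for a good lift $\Phi$.
\end{prop}
\begin{proof}
Such changes of variables preserve property (a) of Proposition~\ref{P:coordinates}. For $f$ as in part (b) of that proposition, the terms of $f^{<0}$ have $|\nu| \geq 3$, so
\begin{equation} \label{eq:polar}
v_{0,3/4}(f^{<0}) \geq 5/4.
\end{equation}
By \eqref{eq:delta}, we can therefore write $\varphi^d(\bx) = (\Phi_0+e)(\bx)$, with $\Phi_0 \in \bX^q + p\calS^d$ and $v_{r,3/4}(e) \geq A$, for $A = 2$ and small $r$. In any such expression with $A \geq 2$, the lift $\Phi_0$ is good. Indeed, $p^{-1}\varphi^d(d\bx)$ is a basis of $\Omega_0$, while the derivatives of $e$ are $O(p^{5/4})$.

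\emph{Step 1: enlarging the polydisc.} In this step we may shrink $r$. By \eqref{eq:good} and the contraction principle, the equation $\Phi_0(\bX+\xi) = \Phi_0(\bX)+e$ has a solution with $v_{r,3/4}(\xi) \geq A - 9/8 \geq 7/8$. The term $\xi^q/p$ is contracting because $q \geq 4$. Put $\bx' = \bx + \xi(\bx)$. Then $\varphi^d(\bx) = \Phi_0(\bx')$, so
\[
\varphi^d(\bx') = (\Phi_0 + e')(\bx'), \qquad e' = \xi^* \circ \Phi_0, \qquad v_{r/q,\,3/(4q)}(e') \geq A - 9/8.
\]
Absorb $e' - (e')^{\leq 0}$ into $\Phi_0$. By Definition~\ref{D:series}(iii), we are back in the initial situation, with $A$ replaced by $q(A-9/8) \geq A+1$.

After finitely many repetitions, we may assume that $e = e^{\leq 0} = O(p^5)$ on $U = U(r,\frac{3}{4q})$. Put $U' = U(qr,\frac34)$. Shrink $r$ for the last time, so that $qr<1/8$ and so that $(\Phi_0-\bX^q)/p$ and $J^{-1}$ are $O(p^{-1/8})$ on both $U$ and $U'$.

\emph{Step 2: removing the denominators.} Suppose that $\varphi^d(\bx) = \Phi(\bx)$ with $\Phi = \Phi_0 + \eta + e$, where on $U$ we have
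\[
\eta \in p\calS^d, \qquad \eta = O(p^5), \qquad e = e^{\leq 0} = O(p^B), \qquad B \geq 5.
\]
Then $\Phi$ maps $U$ into $U'$. Put $\xi = p^{-1}J^{-1}e$ and $\psi = \bX+\xi$. We have $\xi = O(p^{B-9/8})$ on $U$, and $\xi = O(p^{qB-9/8})$ on $U'$ by Definition~\ref{D:series}(iii). In the variables $\psi(\bx)$, Frobenius is given by $\psi^* \circ \Phi \circ \psi^{-1}$. The Cauchy inequalities on $U$ give
\[
\Phi_0 \circ \psi^{-1} = \Phi_0 - e + O(p^{2B-3}), \qquad (\eta+e) \circ \psi^{-1} = \eta + e + O(p^{B+3}).
\]
Hence $\psi^* \circ \Phi \circ \psi^{-1} = \Phi_0 + \eta + O(p^{B+1})$ on $U$. This has the same shape as $\Phi$, with $B+1$ in place of $B$. The iteration converges on $U$, the changes of variables converge on $U'$, and the limit $\Phi_0+\eta$ is a good lift.
\end{proof}

From now on we write $\bx = (w,z)$ for the new tuple, and we embed $\calS$ in $\tA^\dagger_L$ by $f \mapsto f(\bx)$. Its elements are locally analytic. By \eqref{eq:polar}, every element of $\calA_L$ has the form
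\begin{equation} \label{eq:new}
f(\bx), \qquad f \text{ bounded on some } U(r,\tfrac34), \qquad v_{0,3/4}(f^{<0}) \geq 7/8.
\end{equation}

\begin{prop} \label{P:stable}
The ring $\calS$ is stable under $\varphi$ and $G$.
\end{prop}
\begin{proof}
Let $\gamma$ be $\varphi$ or an element of $G$. In the old variables, $\gamma$ is given by a tuple of series satisfying \eqref{eq:polar}. Its integral part is congruent to $(\gamma(u),0,\dots,0)$ modulo $(p,Z)$, where $\gamma(u)$ is viewed as a series in $\pi$. So for small $r$, this tuple maps $U(r,\frac45)$ into $U(pr,\frac34)$. Conjugating by $\psi$, we find that $\gamma(\bx) = f(\bx)$, where $f$ is bounded on some $U(r,\frac45)$ and $\xi = f^{<0}$ has $A := v_{0,4/5}(\xi) \geq 7/8$. Put $f_0 = f-\xi \in \calS^d$.

Since $\gamma$ commutes with $\varphi^d$, we have $f^* \circ \Phi = \Phi^\gamma \circ f$, where $\Phi^\gamma$ denotes the action on coefficients. Both $f_0^* \circ \Phi$ and $\Phi^\gamma \circ f_0$ are congruent to $f_0^q$ modulo $p\calS$. By Definition~\ref{D:series}(iii), $\xi^* \circ \Phi$ is $O(p^{qA})$ for $v_{0,4/5}$, up to a series over $pW(k)$. So \eqref{eq:good} shows that, up to a series over $W(k)$, we have $\xi = O(p^{A'})$ with $A' = \min\{2A,qA-1\}$. As $\xi = \xi^{<0}$, this means that $A \geq A'$, which is impossible for finite $A \geq 7/8$. Hence $\gamma(\bx) = f_0(\bx)$, and substitution of $f_0$ preserves $\calS$.
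\end{proof}

\begin{lemma} \label{L:rigid}
Let $y$ be a vector of locally analytic elements of $\tA^\dagger_L$ such that $y = P\varphi^d(y)$ for a matrix $P$ over $\calS$. Then $y$ has entries in $\calS$.
\end{lemma}
\begin{proof}
Choose $N$ such that $P$ has entries in $S_N$. For small $s$ we have $V_s^1(w^{\pm 1}) = \pm s$ and $V_s^1(z_i/w^N) \geq 0$, so $V_s^1(P) \geq -cs$. By \eqref{eq:V}, it follows that $V_s^\lambda(y) \geq V_{qs}^{\lambda+1}(y) - cs$ for $\lambda \geq 1$. Iterating until $s$ reaches a fixed interval $[r/q,r]$, we see that $V_s^1(y)$ is bounded below as $s \to 0$. By \eqref{eq:V} again, $\varphi^{dn}(y)$ has entries in $\calA_L$ for large $n$. Since $y$ is obtained from $\varphi^{dn}(y)$ by a matrix over $\calS$, its entries have the form \eqref{eq:new}.

Write $y = f(\bx)$ and $\xi = f^{<0}$. Then $\xi - P \cdot (\xi^* \circ \Phi)$ has integral coefficients. By Definition~\ref{D:series}(iii), $v_{0,3/4}(\xi) \geq q\,v_{0,3/4}(\xi)$. As this valuation is positive, $\xi=0$.
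\end{proof}

\begin{prop} \label{P:module}
For every $T$, the module $\tilde{D}(T)$ has a locally analytic basis in which $\varphi$ and all $g \in G$ have matrices over $\calS$.
\end{prop}
\begin{proof}
Take the basis of Proposition~\ref{P:descent} and apply $\varphi^d$ to it. By \eqref{eq:new}, the matrix of $\varphi^d$ in the new basis is $P(\bx)$, where $P = P_0 + O(p^{1/2})$ on $U = U(r,\frac{3}{4q})$ and $P_0$ is invertible over $\calS$. Shrink $r$ so that $\Phi$ maps $U$ into $U' = U(qr,\frac34)$ and $P_0^{\pm 1} = O(p^{-1/8})$ on both regions.

Suppose that $P = P_0+\eta+e$ on $U$, where $\eta = O(p^{1/2})$ is integral and $e = e^{<0} = O(p^B)$ with $B \geq 1/2$. Put $Q = 1+eP_0^{-1}$, so that $Q = 1+O(p^{qB-1/8})$ on $U'$. Then on $U$,
\[
Q^{-1}P\,(Q^* \circ \Phi) = (P_0 + Q^{-1}\eta)(Q^* \circ \Phi) = P_0 + \eta + O(p^{B+1/4}).
\]
Iterating, we obtain a locally analytic basis in which $\varphi^d$ has a matrix $P$ which is invertible over $\calS$. If $\gamma$ is $\varphi$ or an element of $G$, its matrix $A_\gamma$ is locally analytic and satisfies $A_\gamma = P\varphi^d(A_\gamma)\gamma(P)^{-1}$. So it has entries in $\calS$ by Lemma~\ref{L:rigid}.
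\end{proof}

\section{Towers of dimension one}
\label{sec:one}

In this section $d=1$, so that $\calS = \bA^\dagger$. We use a nonlinear form of the Tate--Sen method. Fix a uniformizer $u$. Let $\gamma$ be a generator of $G_m$ with $m$ large, and put $i = i(\gamma)$.

\begin{lemma} \label{L:TS}
If $m$ is large, then for every $n \times n$ matrix $a$ over $E$ with $v(a-1)>3i/4$, the operator $\gamma-a$ is bijective on $(F/E)^n$. Its inverse lowers valuations by at most $3i/4$.
\end{lemma}
\begin{proof}
It suffices to treat $\gamma-1$. Since $\gamma^p-1 = (\gamma-1)^p$ on $E$, the sequence $i(\gamma^{p^j})/p^j$ is nondecreasing, and it is bounded by \eqref{eq:sen}. So we may assume that $i(\gamma^p) \leq (p+\frac14)i$.

Put $D = (\gamma u-u)\,d/du$. On $E$, the operator $D$ raises valuations by at least $i$, and $\gamma-1-D$ raises them by at least $2i$. The derivation $D^p$ commutes with $D$, so $D^p = \alpha D$ with $\alpha \in E^p$. Comparing $D^p(u)$ with $(\gamma-1)^p(u)$ gives $v(\alpha) = i(\gamma^p)-i$. On $E/E^p$ we have $D^{p-1} = \alpha$. So $D$, and hence $\gamma-1$, is invertible on $E/E^p$ with loss at most $5i/4$.

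Given $y \in E^{1/p^j}$, we can thus find $y_1 \in E^{1/p^j}$ with $v(y_1) \geq v(y) - 5i/(4p^j)$ such that $y-(\gamma-1)y_1$ lies in $E^{1/p^{j-1}}$. This remainder has valuation at least $v(y)-i/(4p^j)$. By descending induction on $j$, the operator $\gamma-1$ is bijective on $\bigcup_j E^{1/p^j}/E$, with loss at most
\[
5i/(4p) + \sum_{j \geq 2} i/(4p^j) \leq 3i/4.
\]
Now pass to the completion.
\end{proof}

\begin{prop} \label{P:one}
There is a lift $w \in \tA^\dagger_L$ of $u$ such that the embedding $\calS \to \tA^\dagger_L$, $\pi \mapsto w$, has the following properties.
\begin{enumerate}
\item[(a)]
The ring $\calS$ is stable under $\varphi$ and $G$.
\item[(b)]
Each $\tilde{D}(T)$ has a basis in which $\varphi$ and $G$ have matrices over $\calS$. With respect to any such bases, morphisms have matrices over $\calS$.
\item[(c)]
Each locally analytic vector of $\tA_L^\dagger$ lies in $\varphi^{-n}(\calS)$ for some $n$.
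\end{enumerate}
\end{prop}
\begin{proof}
Let $f_0 \in \pi W(k)[[\pi]]$ lift the series $\gamma(u)$. We solve
\[
\gamma(\varpi+y) = (f_0+f)(\varpi+y)
\]
for $y \in p\tA^r_L$ and $f \in pS_0^r$. Modulo $p$, the linear part of this equation is the map $F \oplus E \to F$ given by $(y,f) \mapsto (\gamma - f_0'(u))y - f$. By Lemma~\ref{L:TS}, it is surjective with bounded loss. Solving one Teichm\"uller coefficient at a time, we see that the linear part itself is surjective for small $r$, with loss at most $cr$ in $v_r$. The initial error has $v_r \geq 1-cr$, and the other terms are at least quadratic. So successive approximation converges for small $r$, and we take $w = \varpi+y$.

As $w \equiv \varpi \pmod p$, we have $\tA^r_L = S_0^r \oplus \ker R_0$ for small $r$. So $S_0^r$ is closed, and $\calS$ is stable under $G_m$. Moreover, $\tA_L^\dagger/\calS$ is $p$-torsion-free and $p$-adically separated, with reduction $F/E$.

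(a) Let $w'$ be $\varphi(w)$ or $g(w)$. Since $G_m$ is normal, $\gamma(w') = f_1(w')$ for a series $f_1 \in \bA^\dagger$, where $f_1'(w') - 1$ reduces to an element of $E$ of valuation at least $i$. If $w' \notin \calS$, write $w' = w''+p^j y$ with $w'' \in \calS$, $j \geq 1$ and $\bar{y} \notin E$. Reducing the equation modulo $p^{j+1}$ gives $(\gamma - \bar{f}_1'(\bar{w}'))\bar{y} \in E$. This contradicts Lemma~\ref{L:TS}.

(b) The module $\tilde{D}(T)/p$ descends uniquely to an \'etale $\varphi$-module over $E$ \cite{fontaine}, and this is trivialized by a finite separable extension of $E$. By Hensel's lemma in that extension, the matrix of $\gamma$ in a fixed basis over $E$ is congruent to $1$ modulo $u^{i-c}$. Increase $m$ so that $i-c>3i/4$.

Lift this basis to $\tilde{D}(T)$. Let $A$ be the matrix of $\gamma$, and choose $A_0 \equiv A \pmod p$ over $\calS$. The approximation argument above solves $A\gamma(1+Y) = (1+Y)(A_0+A_1)$, with $Y$ over $p\tA_L^\dagger$ and $A_1$ over $p\calS$. So we have a basis in which $G_m$ acts over $\calS$. The matrix $Y$ of $\varphi$, of an element of $G$, or of a morphism satisfies an equation $\gamma(Y) = A'YA''$. Here $A'$ and $A''$ have entries in $\calS$ and, for large $m$, reductions close to $1$. The argument for (a) shows that $Y$ has entries in $\calS$.

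(c) By Lemma~\ref{L:TS}, for all small $s$ the operator $\gamma-1$ raises the quotient valuation $v_s$ on $\tA_L^s/S_0^s$ by at most $cs$. Let $y \in \tA^r_L$ be locally analytic. Then $v_r((\gamma-1)^j y) \geq \delta j - c'$ for some $\delta>0$. The same bound holds for $\varphi^n(y)$ and $s = r/p^n$. Once $cs<\delta$, it forces $\varphi^n(y) \in S_0^s$.
\end{proof}

\section{Overconvergent descent}
\label{sec:descent}

We now allow any $d \geq 1$, and use the embedding of \S\ref{sec:frobenius} or \S\ref{sec:one}.

\begin{proof}[Proof of Theorem~\ref{T:A}]
Part (a), the stability of $\calS$, and the fact that $\varphi^d$ is an absolute Frobenius lift preserving each $S_N$ follow from Propositions~\ref{P:normal}, \ref{P:stable} and \ref{P:one}.

We next check continuity. For fixed $r$ and $C$, the set of series satisfying \eqref{eq:S} is compact in $S_N^{r/2}$ when $Nr>C$. It therefore maps homeomorphically onto a closed subset of $W(F)$ with its weak topology. Countably many such sets cover $\calS$. By the Baire category theorem, $g(\bx)$ has entries in one of them for all $g$ in some open subset of $G$. Translating by finitely many elements of $G$, we obtain the same for all $g \in G$. Hence $g \mapsto g(\bx)$ is continuous with values in some $S_N^r$. The same argument applies to the matrices of $G$ in any basis of $\tilde{D}(T)$ in which they have entries in $\calS$.

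The group $G$ acts with bounded orbits on the $E$-vector space $(p,Z)/(p,Z^2)$, where $Z^2$ stands for all quadratic monomials. After a linear change of the $z_i$ over $\bA^\dagger$, which does not alter $\calS$, we may assume that they span a $G$-stable lattice. By the uniform bound \eqref{eq:S} on $g(\bx)$, for $N \gg 0$ the elements $(g(w)/w)^{\pm 1}$ and $g(z_i/w^N)$ then lie in $S_N$ and have power-bounded reductions. They lie in the unit ball of $S_N^r$ for small $r$, uniformly in $g$. So $G$ acts isometrically on $S_N^r$, and $g-1$ tends to $0$ in operator norm as $g \to 1$. This proves (b).

For (c), by Remark~\ref{R:standard}(c) it suffices to show that base extension to $\tA_L^\dagger$ is an equivalence. It is essentially surjective by Propositions~\ref{P:module} and \ref{P:one}(b), together with the continuity just proved. For $d=1$ it is fully faithful by Proposition~\ref{P:one}(b).

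For any $d$, a basis of an \'etale $(\varphi,G)$-module over $\calS$ spans a module over some $S_N^r$ on which $g-1$ tends to $0$ in operator norm. So the basis is locally analytic by Amice's theorem. The matrix $Y$ of a morphism between two base extensions is therefore locally analytic. It satisfies $Y = P'\varphi^d(Y)P^{-1}$ with $P$ and $P'$ invertible over $\calS$. For $d \geq 2$, Lemma~\ref{L:rigid} shows that $Y$ has entries in $\calS$.
\end{proof}

\begin{cor} \label{C:conj}
For every $T$ and every $r>0$, the module $D^r = (T \otimes \tA^r_C)^{\calG_L}$ satisfies
\[
(D^r)^{\la} \otimes_{(\tA_L^r)^{\la}} \tA^r_L \cong D^r.
\]
\end{cor}
\begin{proof}
Take a basis of the $\calS$-module attached to $T$, and apply $\varphi^{-n}$ with $n$ large. The result is a locally analytic basis of $D^r$, and hence a basis of $(D^r)^{\la}$ over $(\tA_L^r)^{\la}$.
\end{proof}

\section{Affinoid elements}
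\label{sec:affinoid}

Affinoid elements are defined in \cite[Definition~12.9]{kedlaya}. The elements of the rings $\varphi^{-n}(\calS)$ are affinoid by Theorem~\ref{T:A}(b), so the case $d=1$ of Theorem~\ref{T:B} follows from Proposition~\ref{P:one}(c). For the converse we use only the following consequence of the definition: the reduction of an affinoid element lies in a $G$-stable subring of $F$ which is the image of a continuous homomorphism from an affinoid algebra over $\FF_p((\overline{\pi}))$.

\begin{hypothesis}
For the rest of the paper, assume that $d \geq 2$. Let $\Lambda$ be the Banach ring of elements of $\tA_L^r$ which are $G_m$-analytic for $v_r$. Here $r$ and $m$ are chosen so that $w^{\pm 1}, z_i \in \Lambda$ and $w$ is topologically nilpotent in $\Lambda$. Let $u$ be the reduction of $w$.
\end{hypothesis}

\begin{lemma} \label{L:roots}
The image of $\Lambda$ in $F$ contains $u^{1/p^j}$ for all $j$.
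\end{lemma}
\begin{proof}
Let $E_\infty$ be the perfect closure of $E$. Since $\varphi^d(y) \in y^q + p\calS$ for $y \in \calS$, induction on $n$ gives $\calS \subset W(E_\infty) + p^n W(F)$ for all $n$. So the ring $\calS' = \calS[1/p] \cap W(F)$ maps to an $E$-subalgebra of $E_\infty$. Since the $z_i$ are divisible by $p$ in $W(F)$, each element of $\calS$ is congruent modulo any power of $p$ to an element of $W(k)[[w]][w^{-1},z] \subset \Lambda$. As $\Lambda$ is $p$-saturated in $W(F)$, its image contains that of $\calS'$.

It remains to exclude the possibility that $\calS'$ maps into $E^{1/p^n}$ for some $n$. The ring $\calS'$ is stable under $y \mapsto (\varphi(y)-y^p)/p$, so in that case all Witt components of $w$ lie in $E^{1/p^n}$. Then $D_{n+j}(w)$ is divisible by $p^j$ for all $j \geq 0$. By concavity, $v_{r/4}(D_{n+j}w) \geq \frac34 j - c$. By Lemma~\ref{L:variation} and \eqref{eq:sen}, we get
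\[
v_{r/4}(gw-w) \geq \tfrac34 dl - c \geq \tfrac32 l - c \qquad (g \in G_l).
\]
So $dw=0$, contrary to Proposition~\ref{P:coordinates}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B} for $d \geq 2$]
Fix $\gamma \in G_0 \setminus \{1\}$. Suppose that $y \in F$ is the reduction of an affinoid element. Let $\mathbf{a}$ be the tuple of images in $F$ of $\overline{\pi}$ and of a set of affinoid generators. For each $n \geq 0$, there is a convergent power series $f_n$ over $F$ such that $g\gamma^n y - \gamma^n y = f_n(g\mathbf{a}-\mathbf{a})$ for $g$ near $1$. The ring of germs of convergent power series is noetherian, so $f_l \in (f_0,\dots,f_{l-1})$ for some $l$. Consequently there are $c_0,\dots,c_l \in F$ with $c_l=1$ and with the following property: if $g_j \in \gamma^{\ZZ}$ tends to $1$ and $b_j = g_j y - y$ is nonzero, then
\begin{equation} \label{eq:relation}
\sum_{n=0}^l c_n\, \gamma^n(b_j)/b_j \to 0.
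\end{equation}
We construct an element of $\Lambda$ whose reduction satisfies no such relation.

Fix a countable dense subset of $F$. Enumerate the tuples $(c_0,\dots,c_{l-1},1)$ of all lengths with entries in this subset, in such a way that each occurs infinitely often. Let $(c_{j,0},\dots,c_{j,l_j})$ be the $j$-th tuple. We put
\[
y = \sum_{j \geq 1} u^{N_j + e_j + 1/p^j},
\]
and choose integers $N_j$, elements $g_j \in \gamma^{p^j\ZZ} \setminus \{1\}$, and exponents $e_j \in \{0,\dots,l_j\}$ recursively, in this order.

By Lemma~\ref{L:roots}, if the $N_j$ grow fast enough, then $y$ is the reduction of a convergent series in $\Lambda$. The change of the $j$-th term under $g$ has valuation $i(g)/p^j$ plus a constant. So if $g_j$ is close enough to $1$, the $j$-th term dominates the earlier ones in $b_j = g_j y-y$, whatever $e_j$ is. It also dominates the later terms if the later exponents are large enough. We can therefore arrange that
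\[
b_j/(u^{e_j}\beta_j) \to 1, \qquad \text{where } \beta_j = u^{N_j+1/p^j}\,\xi_{g_j}^{1/p^j}.
\]

It remains to choose $e_j$. Consider the sums
\[
\sum_{n=0}^{l_j} c_{j,n}\, \frac{\gamma^n(\beta_j)}{\beta_j} \left( \frac{\gamma^n(u)}{u} \right)^{e} \qquad (e = 0,\dots,l_j).
\]
The elements $\gamma^n(u)/u$ are distinct, so their Vandermonde matrix is invertible. The coefficient with $n=l_j$ has valuation $0$. Hence one of these sums has valuation at most a constant $C(l_j)$ depending only on $l_j$. Let $e_j$ be the corresponding exponent.

Given any $(c_0,\dots,c_l)$ with $c_l=1$, there are infinitely many $j$ with $l_j=l$ and $v(c_{j,n}-c_n)>C(l)$ for all $n$. For all large such $j$, the left side of \eqref{eq:relation} has valuation at most $C(l)$. So \eqref{eq:relation} fails, and the lift of $y$ in $\Lambda$ is a locally analytic vector which is not an affinoid element. Applying powers of $\varphi^{-1}$ gives such a vector in $\tA^r_L$ for every $r>0$.
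\end{proof}

\end{document}
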